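\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\cWp}{\mathcal{W}_p}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hn}{\mathcal{H}^n}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\PB}{P_{\mathcal B}}
\newcommand{\se}{\mathsf e}
\newcommand{\sm}{\mathsf m}
\newcommand{\sd}{\mathsf d}
\newcommand{\sT}{\mathsf T}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Shells for an isoperimetric problem with Wasserstein interaction]{Minimality of spherical shells for an isoperimetric problem with a non-local interaction of Wasserstein type}
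\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We minimize, at fixed volume, the perimeter plus $\lambda$ times a power of the cost of transporting a set into its complement. We prove that for large $\lambda$ the minimizer is unique up to translations and is a spherical shell. This holds in every dimension and for all exponents. It follows from a sharp inequality: among bounded sets of given volume and given large perimeter, shells are the only minimizers of the transport cost.
\end{abstract}
\maketitle

\section{Introduction}
This paper is about a model for bilayer membranes which goes back to \cite{PeRo}. Let $W_p$, $p\ge1$, be the Wasserstein distance and identify each set with the Lebesgue measure it carries. For $E\subset\R^d$ put
\[
\cWp(E)=\inf\{W_p(E,F)\ :\ |F|=|E|,\ |F\cap E|=0\}.
\]
Given $\lambda,\alpha>0$, and writing $P$ for the perimeter and $\omega_d$ for the volume of the unit ball, the problem is
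\begin{equation}\label{prob}
\inf_{|E|=\omega_d}P(E)+\lambda\left[\cWp^p(E)\right]^\alpha .
\end{equation}
Candau-Tilh and Goldman \cite[Theorem 1.1]{CG} proved that minimizers exist and have at most $C(1+\lambda)^{\frac{d(1+p)}{1+\alpha p}}$ connected components, with diameters between $C^{-1}(1+\lambda)^{-\frac{1+p}{1+\alpha p}}$ and $C(1+\lambda)^{\frac{(d-1)(1+p)}{1+\alpha p}}$. They also proved that minimizers are balls when $\lambda$ is small. Our first result identifies the minimizers when $\lambda$ is large, and makes all these bounds optimal in $\lambda$. By a \emph{shell} we mean the region between two concentric spheres. Sets are considered up to null sets.

\begin{theorem}\label{thm1}
Let $d\ge2$, $p\ge1$ and $\alpha>0$. There is $\lambda_1$ such that for $\lambda\ge\lambda_1$ the minimizer of \eqref{prob} is unique up to translations and is a shell. Set
\[
h_\lambda=(\alpha p\,\omega_d^{\alpha-1}\lambda)^{-\frac1{1+\alpha p}},\qquad R_\lambda=(2dh_\lambda)^{-\frac1{d-1}}.
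\]
As $\lambda\to\infty$, this shell has thickness $(2+o(1))h_\lambda$, radii $(1+o(1))R_\lambda$ and energy
\[
\frac{\omega_d}{h_\lambda}\left[1+\frac1{\alpha p}+\left(\frac{(d-1)\big((p+3)(d-1)+2\big)}{24}+o(1)\right)\frac{h_\lambda^2}{R_\lambda^2}\right].
\]
Consequently there is $C=C(d,p,\alpha)$ such that, for every $\lambda>0$, a minimizer has at most $C$ components, and each of them has diameter comparable to $(1+\lambda)^{\frac1{(d-1)(1+\alpha p)}}$ within a factor $C$.
\end{theorem}

We deduce it from our second result, in which $\lambda$ and $\alpha$ do not appear.

\begin{theorem}\label{thm2}
Let $d\ge2$ and $p\ge1$. There is $P_0$ with the following property. If $E$ is bounded, $|E|=\omega_d$ and $P_0\le P(E)<\infty$, and if $S$ is a shell with the same volume and perimeter, then
\[
\cWp(E)\ge\cWp(S),
\]
with equality only if $E$ is a translate of $S$.
\end{theorem}

Applied to many distant copies of a bounded set $E$, this gives $\cWp(E)P(E)\ge|E|^{1+1/p}$ (see \eqref{Theta}), which is the interpolation inequality of \cite[Proposition 2.5]{CG} with its best constant.

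\begin{remark}\label{rem}
The thresholds $\lambda_1$ and $P_0$ come from a compactness argument, and we do not classify the minimizers for intermediate $\lambda$. These need not be balls or shells. Take $d=2$, $p=1$ and $S=B_{\sqrt{1+a^2}}\setminus B_a$ with $0\le a\le1/2$. The radial transport which splits $S$ at the radius $c=\sqrt2a$ and the potential $(\sqrt2-c-||x|-c|)_+$ give
\[
\tfrac3{2\pi}\mathcal W_1(S)=2\sqrt2-2(1+a^2)^{3/2}+(4\sqrt2-2)a^3 .
\]
This decreases in $a$ and exceeds $0.597$ for $a\le0.36$, whereas $P(S)>2.84\pi$ for $a\ge0.36$. Two distant discs of area $\pi/2$ have $\frac3{2\pi}\mathcal W_1=2-\sqrt2<0.586$ and $P=2\sqrt2\pi<2.83\pi$. So Theorem \ref{thm2} fails without a lower bound on $P(E)$. Moreover, for $\lambda=(0.59\cdot2\pi/3)^{-\alpha}$ and $\alpha$ large, no minimizer of \eqref{prob} is a ball or a shell.
\end{remark}

Let us describe the proof. For a thin layer the energy does not see the shape at leading order, and the shell is selected by a curvature term of lower order. In high dimension this term is too large to rule out small holes, so we use no regularity theory. We cut the set along the rays of an auxiliary $L^1$ transport problem, tuned so that the resulting lower bound is exact on the shell (Section \ref{sec2}). We then show that every competitor at least as good as the shell is close to a double sphere (Section \ref{sec3}). This rests on a sharp bound for the $L^2$ norm of the mean curvature in terms of the area. A stability estimate for double spheres with defects finishes the proof (Section \ref{sec4}).

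\medskip
\textbf{Related results in the literature.} Existence for \eqref{prob} was studied in \cite{BCL,XZ} and settled in \cite{CG,NTV}. Balls maximize $\cWp$ by \cite{BCT,CGM}; see also the thesis \cite{thesis}. The closest works on thin layers concern $p=1$. For $d=2$, Peletier and R\"oger \cite{PeRo} proved $\Gamma$-convergence to the elastica energy. For $d=3$, Lussardi, Peletier and R\"oger \cite{LPR} obtained a lower estimate and a recovery sequence, and conjectured compactness and the liminf inequality. We know of no earlier exact identification of the minimizers for large $\lambda$, even in the plane.

The idea of reading off a bending energy along transport rays is from \cite{PeRo,LPR}. Rays were also used to compare perimeter and transport in \cite{CF}. From \cite{CG} we take the use of radial Kantorovich potentials in the dual problem and the compactness scheme. Section \ref{sec4} is modelled on Fuglede's argument \cite{Fug}. Proposition \ref{prop:will} is classical for $d\le3$ (Fenchel, Willmore), and for surfaces in $\R^3$ there is now an $L^1$ version \cite{LiLi}. Our proof uses the ABP method of Cabr\'e and Brendle \cite{Cab,Bre}; see \cite{San2,Tsi} for extensions of Brendle's isoperimetric inequality to varifolds.

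\section{The non-local energy}\label{sec2}
We write $n=d-1$. Constants $c,C>0$ depend only on $d$ and $p$, and $C_K$ may also depend on a parameter $K$.

\subsection{Radial layers}
For $k$ near $0$ and $m$ near $1$ set
\[
j_k(t)=(1+kt)^n,\quad M(t)=\int_0^tj_k,\quad \ell^\pm=\pm M^{-1}(\pm m),\quad T=M^{-1}(M+m).
\]
Thus $T$ moves the mass $j_k\,dt$ from $(-\ell^-,0)$ to $(0,\ell^+)$, across a sphere of signed curvature $k$. Define $a,b$ on $[-2,2]$ by
\[
a'(s)=p(T(s)-s)^{p-1},\quad b'(t)=-p(t-T^{-1}(t))^{p-1},\quad a(-\ell^-)=b(\ell^+)=0 .
\]
The sum $a(s)+b(T(s))+(T(s)-s)^p$ does not depend on $s$, and equals $(p+1)m^p$ if $k=0$. We fix $m=m(k)$ so that it equals $p+1$, and write $a_k,b_k,\ell_k^\pm$. All these are smooth in $k$. Since $t\mapsto b_k(t)+(t-s)_+^p$ is minimal at $T(s)$,
\begin{equation}\label{adm}
a_k(s)+b_k(t)\ge p+1-(t-s)_+^p .
\end{equation}
Put
\[
L_k=\ell_k^-+\ell_k^+,\qquad \mathcal N_k[J]=\int_{-\ell_k^-}^0a_kJ+\int_0^{\ell_k^+}b_kJ,\qquad N(k)=\mathcal N_k[j_k].
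\]
The cost of $T$ is $(p+1)m-N(k)$. Reflection in $t$ shows that $m$, $L_k$ and $N$ are even in $k$. From $M^{-1}(s)=s-\frac n2ks^2+\frac{n(2n+1)}6k^2s^3+O(k^3)$ we find that the cost of $T$ is $m^{p+1}(1+\gamma k^2+O(k^3))$, and
\begin{equation}\label{expN}
\ell_k^\pm=1\mp\tfrac n2k+O(k^2),\quad N(k)=p-\gamma k^2+O(k^4),\quad \gamma=\frac{pn((p+3)n+2)}{24}.
\end{equation}
Integrating \eqref{adm} along the map associated with $k'$ gives $N(k')\le\mathcal N_k[j_{k'}]$, with equality at $k'=k$. Also $\int_{-\ell_k^-}^0a_k'j_k=-\int_0^{\ell_k^+}b_k'j_k$ and $j_k'=nkj_k-k^2\partial_kj_k$. Hence
\begin{equation}\label{ident}
\mathcal N_k[\partial_kj_k]=N'(k),\qquad a_k(0)-b_k(0)=\mathcal N_k[j_k']=nkN(k)-k^2N'(k).
\end{equation}

For small $\ka>0$ let $k_\pm=\pm\ka+O(\ka^2)$ solve $1/k_\pm=\pm1/\ka+\ell^-_{k_\pm}$. Let $S_\ka$ be the shell with radii $R_\pm=1/|k_\pm|$. It consists of two layers which meet at the radius $1/\ka$. Transporting them radially gives
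\[
\cWp^p(S_\ka)\le\mathcal T_\ka:=(p+1)|S_\ka|-\sum_\pm|\Sn|R_\pm^nN(k_\pm).
\]
By continuity, every shell whose radii have ratio close to $1$ is homothetic to some $S_\ka$ with $\ka$ small. Theorem \ref{thm2} therefore follows from the next statement.

\begin{proposition}\label{prop:main}
If $\ka$ is small and $E$ is a bounded set with
\begin{equation}\label{hyp}
|E|=|S_\ka|,\qquad P(E)=P(S_\ka),\qquad\cWp^p(E)\le\mathcal T_\ka,
\end{equation}
then $E$ is a translate of $S_\ka$ and $\cWp^p(E)=\mathcal T_\ka$.
\end{proposition}

From now on we consider a sequence of sets satisfying \eqref{hyp} with $\ka\to0$, and omit the index. It suffices to reach the conclusion for the late terms of a subsequence. Define multipliers $\Lambda,\Pi$ by the two equations
\begin{equation}\label{EL}
\Lambda nk_\pm+\Pi=a_{k_\pm}(0)-b_{k_\pm}(0).
\end{equation}
Divide by $k_\pm$ and use \eqref{expN}, \eqref{ident} and $k_+^2-k_-^2=O(\ka^3)$. This gives
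\[
\Pi=O(\ka^4),\qquad\Lambda=p-\tfrac{n-2}n\gamma\ka^2+O(\ka^3).
\]
With $\F(E)=\Lambda P(E)+\cWp^p(E)+(\Pi-p-1)|E|$, assumption \eqref{hyp} yields
\begin{equation}\label{upper}
\F(E)\le\F_\ka:=\sum_\pm|\Sn|R_\pm^n(\Lambda-N(k_\pm))+\Pi|S_\ka|=\ka^{2-n}\big(\tfrac4n\gamma|\Sn|+o(1)\big).
\end{equation}

\subsection{Decomposition along transport rays}
Set $L=\max_\pm L_{k_\pm}+\ka^{5/2}$. Since $L_k$ is even, $L=2+O(\ka^2)$ and $\ka^{5/2}\le L-L_{k_\pm}\le2\ka^{5/2}$. Let $w$ be the affine function such that
\begin{equation}\label{weight}
\int_0^oj_k(t-o)\,dt=\int_o^Lw(t)j_k(t-o)\,dt\qquad\text{for }k=k_\pm,\ o=\ell^-_k .
\end{equation}
These equations say that $w-1$ takes prescribed values of size $O(\ka^{5/2})$ at the barycenters of $j_k(t-o)\,dt$ on $(o,L)$. The barycenters are $\frac32\pm\frac n3\ka+O(\ka^2)$, so $w$ exists and $w=1+O(\ka^{3/2})$ on $[0,L]$. Let $u$ minimize
\[
\int_Eu+\int_{E^c}\int_{u(x)}^Lw(t)\,dt\,dx
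\]
among $1$-Lipschitz functions with values in $[0,L]$. Competitors may be raised to $\min(\operatorname{dist}(\cdot,E),L)$, so we can work in a large ball, outside of which $u=L$.

A \emph{ray} is a maximal open segment along which $u$ increases at unit speed. We parametrize a ray $q$ by $t=u\in I_q$. We use the following facts from \cite{CFM,Kla}. The rays of a $1$-Lipschitz function are disjoint and their endpoints form a null set. On their union, the Lebesgue measure disintegrates as $J_q(t)\,dt\,dq$, where $J_q$ is positive and log-concave on $I_q$. Let $E_q\subset I_q$ be the trace of $E$, let $F_q=I_q\setminus E_q$, and let $P_q$ be the sum of $J_q$ over the essential boundary of $E_q$ in $I_q$.

\begin{lemma}\label{lem:rays}
Up to null sets, $\{u=0\}\subset E$, $\{u=L\}\subset E^c$, and $\{0<u<L\}$ is the union of the rays. Moreover $P(E)\ge\int P_q\,dq$, and for a.e.\ $q$
\begin{equation}\label{bal}
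\int_{E_q\cap(0,t)}J_q\ge\int_{F_q\cap(0,t)}wJ_q\quad\text{for all $t$, with equality for }t=L .
\end{equation}
\end{lemma}
\begin{proof}
The function $u$ minimizes the linearized functional $v\mapsto\int v(\one_E-w(u)\one_{E^c})$. The constraint $0\le v\le L$ is strictly satisfied by $v=L/2$, so it has Lagrange multipliers. These are measures $m_0,m_L\ge0$ on $\{u=0\}$ and $\{u=L\}$. By Kantorovich duality there is a plan from $\one_E+m_L$ to $w(u)\one_{E^c}+m_0$ concentrated on $\{u(y)-u(x)=|x-y|\}$.

No mass can leave $\{u=L\}$ or enter $\{u=0\}$. This gives the two inclusions, and shows that the mass which moves has absolutely continuous marginals. Since $\nabla u=0$ a.e.\ on $\{u=0\}\cup\{u=L\}$, it neither starts nor ends there. On $\{0<u<L\}$ the two marginals are mutually singular, so all the mass moves forward along rays. This proves the covering claim and \eqref{bal}. For the perimeter bound, mollify $\one_E$, bound the gradient from below by the derivative along rays, and use Fatou's lemma and lower semicontinuity on each ray.
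\end{proof}

We regularize $u$ as in \cite{LL}. With $s=1/20$, let
\[
\tilde u(x)=\frac s2+\sup_y\inf_z\Big(u(z)+\frac{|z-y|^2}{4s}-\frac{|y-x|^2}{2s}\Big).
\]
Then $\tilde u$ is $1$-Lipschitz, $|D^2\tilde u|\le C$ and $|\tilde u-u|\le s$. Also $\tilde u(x)=u(x)$ whenever a ray extends by $s$ on both sides of $x$. Apply the area formula to $(z,t)\mapsto z+t\nabla\tilde u(z)$, with $z$ in a generic level set of $\tilde u$ near $1$. It shows that for a.e.\ ray with $I_q\supset[\frac12,\frac32]$,
\[
J_q(t)=J_q(1)\prod_{i=1}^n(1+k_i(t-1)),\qquad k_i\in\R .
\]
Let $\eta=\eta(d,p)>0$ be small; it is fixed in Lemma \ref{lem:taylor}. We call a ray \emph{good} if $I_q=(\eps_-,L-\eps_+)$ and $E_q=(\eps_-,t_0)$ with $\eps_\pm,|t_0-1|,|k_i|\le\eta$. The other rays are \emph{bad}.

\begin{lemma}\label{lem:bad}
For a.e.\ ray, $\int J_q\le CP_q$. For small $\ka$ and a.e.\ bad ray,
\[
N_q:=\int_{E_q}tJ_q+\int_{F_q}(L-t)J_q\le(1-c)P_q .
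\]
\end{lemma}
\begin{proof}
Normalize $\sup J_q=1$. By log-concavity, $J_q$ is a concave function of the mass coordinate. By \eqref{bal}, $E_q$ has a boundary point in the middle four fifths of the mass. So $P_q\ge1/10$, which proves the first claim.

Suppose that $N_q\ge(1-o(1))P_q$ for a sequence of bad rays with $\ka\to0$. Then $P_q\le C$ and $\int J_q\ge c$. Along a subsequence, $J_q$ converges to a log-concave $J$ which is positive on an open interval $I\subset(0,2)$ and vanishes outside $\bar I$. Also $E_q$ converges to a set $E'\subset I$ satisfying \eqref{bal} with $w=1$. Let $T$ be the monotone map from $J\one_{E'}$ to $J\one_{I\setminus E'}$, so that $T(t)>t$. The weighted perimeter $P'$ of $E'$ satisfies
\[
P'\le\lim N_q=\int_{E'}(2-(T-t))J .
\]
We bound $P'$ from below using the idea of displacement convexity \cite{McC}. Fix $z\in I\cap\partial E'$. On $\{t\in E':t<z<T(t)\}$ the function $\theta=(z-t)/(T-t)$ is decreasing with values in $[0,1]$. Since $T'=J/J(T)$ and $J(z)\ge J^{1-\theta}J(T)^\theta$,
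\[
-\theta'=\frac{1-\theta+\theta T'}{T-t}\ge\frac{(T')^\theta}{T-t}\ge\frac J{J(z)(T-t)} .
\]
Integrating and summing over $z$ gives $P'\ge\int_{E'}J/(T-t)$. Hence $T=t+1$ on $E'$. As $I\subset(0,2)$ is an interval, this forces $E'=(0,1)$, $I=(0,2)$ and $J(t+1)=J(t)$, so $J$ is constant. The $J_q$ are then polynomials as above, with $k_i\to0$, so $J_q\to1$ uniformly. Finally $P_q\le(1+o(1))N_q\to1$, so $E_q$ has a single boundary point. The rays are thus eventually good, a contradiction.
\end{proof}

Let $\cG$ and $\cB$ be the unions of the good and of the bad rays. Put
\[
\PB=P(E)-\int_{\rm good}P_q\,dq\ge\int_{\rm bad}P_q\,dq\ge c|\cB| .
\]
For a level $t_*\in(\frac34,\frac54)$ let $U=\{\tilde u<t_*\}$, $\Sigma=\{\tilde u=t_*,\nabla\tilde u\neq0\}$ and $G=\Sigma\cap\cG$. Let $\nu$ be the outer normal, $A=D\nu$ the second fundamental form, and $H=\tr A$. Almost every point of $\{\frac34<\tilde u<\frac54\}$ lies in $\cG\cup\cB$, and $|A||\nabla\tilde u|\le C$. By the coarea formula we can choose a generic $t_*$ with
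\begin{equation}\label{badsurf}
\int_{\Sigma\setminus G}(1+|A|)\le C\PB .
\end{equation}
The $C^{1,1}$ hypersurface $\Sigma$ is $\Hn$-equivalent to the reduced boundary of $U$. It is \emph{closed}, in the sense that there are compactly supported cut-offs $\varphi_i\to1$ on $\Sigma$ with $\int_\Sigma|\nabla\varphi_i|\to0$. Indeed, for a cut-off between $|\nabla\tilde u|=\delta$ and $|\nabla\tilde u|=2\delta$, the integral of this quantity over all levels is at most $C|\{\delta\le|\nabla\tilde u|\le2\delta\}|$, which tends to $0$. Hence Stokes' theorem, the identity $\int_\Sigma\dv_\Sigma X=\int_\Sigma HX\cdot\nu$ and the Michael--Simon inequality \cite{MS}
\begin{equation}\label{MS}
\|\varphi\|_{L^{n/(n-1)}(\Sigma)}\le C\int_\Sigma\big(|\nabla\varphi|+|H\varphi|\big)
\end{equation}
hold on $\Sigma$. For $n=1$ the norm on the left is that of $L^\infty$.

We index good rays by their point $z\in G$, so that they read $t\mapsto z+(t-t_*)\nu$. By the area formula we may take $dq=d\Hn(z)$ and $J(t)=\det(I+(t-t_*)A)$. Since $U$ and $\{u<t_*\}$ differ only inside $\cB$,
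\begin{equation}\label{constr}
P(E)=\PB+\int_GJ(t_0),\qquad|E|=|U|+\int_G\int_{t_*}^{t_0}J+O(\PB).
\end{equation}

\subsection{A lower bound}
Given functions $\phi,\psi$ on $[0,L]$, we assign to a good ray the energy
\[
\mathsf f[\phi,\psi]=\Lambda J(t_0)-\int_{\eps_-}^{t_0}\phi J-\int_{t_0}^{L-\eps_+}\psi J+\Pi\int_{t_*}^{t_0}J .
\]
The next proposition is a duality bound in which $\phi$ and $\psi$ may vary from ray to ray. Put $\varrho(t)=\min(\ka t^{1/2},\ka^{1/2}t)$.

\begin{proposition}\label{prop:dual}
Let $(\phi_\zeta,\psi_\zeta)$, $\zeta\in\R^d\times\Sn$, be functions on $[0,L]$, independent of $\zeta$ if $p=1$. Assume that for some $0\le\tau\le K\ka^2$ and some function $0\le D\le K$,
\begin{gather*}
\phi_\zeta(s)+\psi_\zeta(t)\ge p+1-(t-s)_+^p,\qquad\psi_\zeta\ge0,\qquad\psi_\zeta(L)=0,\qquad\phi_\zeta(0)\le\tau,\\
|\phi_\zeta(t)-pt|+|\psi_\zeta(t)-p(2-t)|\le K\ka,\\
|\phi_{\zeta'}-\phi_\zeta|(t)+|\psi_{\zeta'}-\psi_\zeta|(L-t)\le(\varrho(t)+\tau)\big(D(\zeta)|\zeta'-\zeta|+K|\zeta'-\zeta|^2\big).
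\end{gather*}
Then for $\ka$ small depending on $K$, with $\zeta=(z,\nu)$ on $G$,
\begin{multline*}
\F(E)\ge\int_G\mathsf f[\phi_\zeta,\psi_\zeta]+\Pi|U|+c\PB-\tau|\{u=0\}|\\
-\int_G\Big(C\ka^2D(\zeta)^2+C_K\ka^{1/2}(\eps_-^2+\eps_+^2+\tau)\Big).
\end{multline*}
\end{proposition}
\begin{proof}
Define $\bar\phi$ on $E$ as $\phi_{(z,\nu)}(u)$ on the good ray through $z$, as $pu+K\ka$ on $\cB$, and as $\tau$ on $\{u=0\}$. Define $\bar\psi\ge0$ on $E^c$ as $\psi_{(z,\nu)}(u)$ on good rays, as $p(L-u)+C_K\ka$ on $\cB$, and as $0$ on $\{u=L\}$. We claim that, outside null sets of $x\in E$ and $y\in E^c$,
\begin{equation}\label{claim}
p+1-|x-y|^p\le\bar\phi(x)+\bar\psi(y)+\mathsf r(x)+\mathsf r(y).
\end{equation}
Here $\mathsf r\ge0$ vanishes outside $\cG$, and its integral along each good ray is bounded by the last integrand in the statement. Granting this, we integrate \eqref{claim} against any plan from $E$ into $E^c$ with second marginal at most $\one_{E^c}$. By Lemma \ref{lem:bad}, the set $\cB$ contributes at most $(p-c)\PB$. The proposition then follows from \eqref{constr}.

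For $p=1$, \eqref{claim} holds with $\mathsf r=0$. Let $p>1$, and put
\[
\ell=|x-y|,\qquad e=(y-x)/\ell,\qquad\mathsf s=\ell-(u(y)-u(x))\ge0 .
\]
If $\mathsf s\ge\frac14$ or $|\ell-1|\ge\frac14$, then $p+1-\ell^p\le pu(x)+p(2-u(y))-c$, and \eqref{claim} holds for small $\ka$. Otherwise $\ell^p\ge(u(y)-u(x))^p+c\,\mathsf s$. So with $\zeta'=(x+(t_*-u(x))e,e)$,
\[
p+1-\ell^p\le\phi_{\zeta'}(u(x))+\psi_{\zeta'}(u(y))-c\,\mathsf s .
\]
If $x\notin\cG$ then $\phi_{\zeta'}(u(x))\le\bar\phi(x)$, and likewise for $y$.

Suppose that $x$ lies on the good ray with data $\zeta=(z,\nu)$. Put $t=u(x)$ and $\vartheta=|e-\nu|$, so that $|\zeta'-\zeta|\le3\vartheta$. The initial point of the ray is $x'=x-(t-\eps_-)\nu$, and $u(y)-u(x')\le|y-x'|$. Expanding $|y-x'|^2$ gives $\mathsf s\ge c(t-\eps_-)\vartheta^2$. Hence
\[
\phi_{\zeta'}(t)-\bar\phi(x)-\tfrac c3\mathsf s\le C(\varrho(t)+\tau)(D\vartheta+K\vartheta^2)-c'(t-\eps_-)\vartheta^2 .
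\]
Let $\mathsf r(x)$ be the supremum of the right-hand side over $\vartheta\in[0,2]$. For $t\le2\eps_-+\ka^{-1/2}\tau$ we have $\mathsf r\le C_K(\ka^{1/2}\eps_-+\tau)$, so this zone contributes at most $C_K\ka^{1/2}(\eps_-^2+\tau)$. For larger $t$ we have $t-\eps_-\ge t/2$ and $\varrho+\tau\le2\ka^{1/2}t$. The term with $K\vartheta^2$ is then absorbed, and
\[
\mathsf r\le CD^2(\varrho+\tau)^2/t\le CD^2(\ka^2+\ka^{1/2}\tau).
\]
If $y\in\cG$ we argue in the same way, with $t=L-u(y)$, $\eps_+$ and the final point of the ray. The only change is that $|\zeta'-\zeta|\le3\vartheta+\mathsf s$. This adds a term $C_K\ka\,\mathsf s$, which is absorbed by the last third of $c\,\mathsf s$.
\end{proof}

We shall use the pairs $\phi^{k,o}=a_k(\cdot-o)$ and $\psi^{k,o}=(b_k(\cdot-o))_+$ in two cases:
\[
\text{(a)}\ \ |k|\le K\ka,\ \ o=L-\ell_k^+;\qquad\qquad\text{(b)}\ \ k=k_\pm,\ \ o=\ell_k^- .
\]
For $p=1$ we have $L_k=2$, and in each case the pair does not depend on $k$. Put
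\[
\hat k=\frac k{1+k(t_*-o)},\qquad\hat J(t)=(1+\hat k(t-t_*))^n=\hat J(o)j_k(t-o).
\]
With $\mathcal L[J]=\Lambda J(o)-\mathcal N_k[J(o+\cdot)]+\Pi\int_{t_*}^oJ$, define
\[
\se=\mathcal L[\hat J],\qquad\sm=\tfrac1n\mathcal L[\partial_{\hat k}\hat J],\qquad\sd^2=|A-\hat kI|^2+(t_0-o)^2+\eps_-^2+\eps_+^2 .
\]

\begin{lemma}\label{lem:taylor}
If $\eta$ is small, then for small $\ka$ every good ray satisfies
\[
\mathsf f[\phi^{k,o},\psi^{k,o}]\ge\se+\sm(H-n\hat k)+c\,\sd^2-
\begin{cases}C_K\ka^3&\text{in case (a)},\\ C\ka^{5/2}\eps_+&\text{in case (b)}.\end{cases}
\]
Moreover, with constants depending on $K$ in case (a),
\begin{equation}\label{em}
\se=\gamma\big(k^2-\tfrac{n-2}n\ka^2\big)+O(\ka^3),\qquad n\sm=2\gamma k+O(\ka^2),
\end{equation}
and in case (b)
\begin{equation}\label{crit}
\se-\hat k\sm+\Pi/(n\hat k)=0 .
\end{equation}
\end{lemma}
\begin{proof}
Formulas \eqref{em} follow from $\hat J=\hat J(o)j_k(\cdot-o)$, \eqref{expN} and \eqref{ident}. In case (b), \eqref{ident} and \eqref{EL} give $\mathcal L[\hat J']=-\Pi$. Since $\hat J'=n\hat k\hat J-\hat k^2\partial_{\hat k}\hat J$, this is \eqref{crit}.

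Write $A'=A-\hat kI$, $H'=\tr A'$ and $s=t_0-o$. Write also $\eps_-=o-\ell_k^-+e_-$ and $\min(L-\eps_+,o+\ell_k^+)=o+\ell^+_k-e_+$. Then $\mathsf f$ is a smooth function of $(A',s,e_-,e_+)$, equal to $\se$ at the origin. Its differential there is
\[
\sm H'+\hat J(o)\big(\Lambda nk+\Pi-a_k(0)+b_k(0)\big)s .
\]
The coefficient of $s$ is $O(\ka^3)$ in case (a) and zero in case (b). The Hessian of $\mathsf f$ is within $O(\eta)$ of its value at the origin for $\ka=0$. For $\ka=0$ we have $\Lambda=p$, $\Pi=0$, $\phi=pt$ and $\psi=p(2-t)$. Using $\int_{-1}^1(1-|t|)t^2dt=\frac16$, the quadratic part of $\mathsf f/p$ is found to be
\begin{multline*}
sH'-s^2-\tfrac1{12}(H'^2-|A'|^2)+\tfrac12(e_-^2+e_+^2)\\
=\tfrac16H'^2+\tfrac1{12}|A'|^2+\tfrac12(e_-^2+e_+^2)-(s-\tfrac12H')^2 .
\end{multline*}
The ray satisfies $\int_{\eps_-}^{t_0}J=\int_{t_0}^{L-\eps_+}wJ$ by \eqref{bal}. The data $J=\hat J$, $t_0=o$, $\eps_\pm=0$ satisfy this equation exactly in case (b), by \eqref{weight}, and up to $O(\ka^{3/2})$ in case (a). Subtracting,
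\[
2s-H'=\eps_--\eps_++O(\eta\sd),
\]
with an extra $O(\ka^{3/2})$ in case (a). In case (a), $e_-=\eps_-+O(\ka^2)$ and $e_+=\eps_+$. In case (b), $e_-=\eps_-$ and $(\eps_+-2\ka^{5/2})_+\le e_+\le\eps_+$. Up to $O(\eta\sd^2)$ and the stated errors, the quadratic form is therefore at least $\frac1{12}|A'|^2+\frac14(\eps_-+\eps_+)^2$. Since $\eps_\pm\ge0$ and the last display controls $s$, this bounds $c\,\sd^2$ from above, up to the same errors. It remains to take $\eta$ small.
\end{proof}

\section{Convergence to a double sphere}\label{sec3}
\subsection{A sharp inequality for the mean curvature}
Let $V$ be an integral $n$-varifold in $\R^d$ with weight $\mu$, and let $S$ be the projection onto its tangent plane. Its mean curvature $\mathbf H$ is defined by $\int S:DX\,d\mu=\int\mathbf H\cdot X\,d\mu$, and is normal $\mu$-a.e.\ \cite{Bra}. We recall Almgren's theorem \cite{Alm} (see also \cite{San}): if $V\ne0$ has compact support and $|\mathbf H|\le n$, then $\mu(\R^d)\ge|\Sn|$, with equality only for unit spheres of multiplicity one. We need it under an integral assumption.

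\begin{proposition}\label{prop:will}
Let $V\neq0$ be an integral $n$-varifold in $\R^d$ with finite mass and $\int|\mathbf H|^2d\mu\le n^2\mu(\R^d)$. Then $\mu(\R^d)\ge|\Sn|$, with equality only if $V$ is a unit sphere of multiplicity one.
\end{proposition}
\begin{proof}
Put $g(h)=\frac n{2d}(1-h^2)$ and $\Psi(g,h)=d\int_{-1}^1(g+hy)_+^n\,dy$.

\emph{Step 1: $\Psi(g(h),h)\le1$ for $h\ge0$, strictly unless $h\in\{0,1\}$.} Let $h_0=\frac n{2d}$. The function $\Psi$ is nondecreasing in $g$ and in $h\ge0$. So for $h\le h_0$,
\[
\Psi(g(h),h)\le\Psi(h_0,h_0)=2(n/d)^n\le1,
\]
and the first inequality is strict if $h>0$. For $h\ge h_0$ we have $\Psi(g(h),h)=(g(h)+h)_+^d/h$, and we must show that $\varphi(h)=h^{1/d}-h-g(h)$ is positive for $h\ne1$. We have just seen that $\varphi(h_0)>0$. Moreover $\varphi(1)=\varphi'(1)=0$, and $\varphi''=\frac nd(1-\frac1dh^{1/d-2})$ is increasing and positive at $1$. So $\varphi$ is concave and then strictly convex, and the claim follows.

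\emph{Step 2: with $\mathbf h=\mathbf H/n$,}
\begin{equation}\label{abp}
|\Sn|\le\int\Psi\big(g(|\mathbf h|),|\mathbf h|\big)\,d\mu .
\end{equation}
By assumption $\int g(|\mathbf h|)\,d\mu\ge0$. Fix $\delta>0$. Using rectifiability, the density bound and Vitali's theorem, choose finitely many disjoint cylinders $C_i$ with the following properties. The center $x_i$ is a Lebesgue point of $\mathbf h$, the axis is normal to $V$ at $x_i$, and $\mu(\partial C_i)=0$. The radius $r_i$ satisfies $\omega_nr_i^n\le(1+\delta)\mu(C_i)$, and the height is at most $\delta r_i$. Finally, the step functions $\bar{\mathbf h}=\sum\mathbf h(x_i)\one_{C_i}$ and $\bar g=\sum g(|\mathbf h(x_i)|)\one_{C_i}$ satisfy
\[
\int\big(|\mathbf h-\bar{\mathbf h}|+|g(|\mathbf h|)-\bar g|\big)\,d\mu<\delta\mu(\mathcal C),\qquad\mathcal C=\bigcup_iC_i .
\]

Let $\mu_\eps$, $S_\eps$, $\mathbf h_\eps$ be the convolutions of $\mu$, $S\mu$, $\mathbf h\mu$ with a Gaussian of width $\eps$. Then $\dv S_\eps=-n\mathbf h_\eps$. The matrix $S_\eps$ is positive definite. Otherwise $S$ would be constant, and testing with cut-offs of $X=Sx$ would give $\mu=0$. For small $\eps$ the function
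\[
f=n(\bar g+\delta\one_{\mathcal C})\mu_\eps-n|\mathbf h_\eps-\bar{\mathbf h}\mu_\eps|
\]
has positive integral. So there is a large ball $B\supset\mathcal C$ with $\int_Bf=\beta\int_{\partial B}\mu_\eps$ for some $\beta>1$. Solve
\[
\dv(S_\eps\nabla v)=f\ \text{ in }B,\qquad S_\eps\nabla v\cdot\nu_B=\beta\mu_\eps\ \text{ on }\partial B .
\]
Then $v\in W^{2,q}(B)$ for all $q<\infty$. For $|\xi|<1$, the function $v-\xi\cdot x$ has positive derivative along the outward vector $S_\eps\nu_B$ on $\partial B$, so its minimum is interior. Let $\Gamma$ be the set of all these minimum points. By the area formula, $\omega_d\le\int_\Gamma\det D^2v$. Almost everywhere on $\Gamma$ we have $D^2v\ge0$ and
\[
(S_\eps/\mu_\eps):D^2v\le n(\bar g+\delta\one_{\mathcal C}+\bar{\mathbf h}\cdot\nabla v).
\]
Since $S_\eps/\mu_\eps$ is an average of projections of rank $n$, the left-hand side is at least the sum of the $n$ smallest eigenvalues of $D^2v$. By the arithmetic-geometric inequality,
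\[
\omega_d\le\sum_i\int_{\Gamma\cap C_i}(\bar g+\delta+\bar{\mathbf h}\cdot\nabla v)_+^n\,\Delta v .
\]
In $C_i$ choose coordinates whose last axis is that of the cylinder, so that $\bar{\mathbf h}\cdot\nabla v=|\bar{\mathbf h}|\partial_dv$. On the trace of $\Gamma$ on a line in the $j$-th direction, $\partial_jv$ is monotone with values in $(-1,1)$. Integrating along lines, the term $\partial_{dd}v$ contributes at most $\omega_nr_i^n\Psi(\bar g+\delta,|\bar{\mathbf h}|)/d$. The other terms contribute at most $C\delta r_i^n$, because $g(h)+h$ is bounded above. The function $\Psi(g(h)+\delta,h)$ vanishes for large $h$ and converges uniformly as $\delta\to0$. Letting $\delta\to0$ gives \eqref{abp}.

Steps 1 and 2 give $\mu(\R^d)\ge|\Sn|$. If equality holds then $|\mathbf H|\le n$ a.e. The support is then compact by the monotonicity formula, and Almgren's theorem applies.
\end{proof}

\subsection{Identification of the limit}
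\begin{proposition}\label{prop:conv}
We have
\begin{equation}\label{apriori}
\PB+\int_G\big(|A|^2+(t_0-1)^2+\eps_-^2+\eps_+^2\big)\le C\ka^{2-n}.
\end{equation}
Moreover $|\ka U|\to0$ and $\Hn(\ka\Sigma)\to2|\Sn|$. Up to translations and a subsequence, $\ka\Sigma$ converges as a varifold to the unit sphere with multiplicity two.
\end{proposition}
\begin{proof}
Let $X$ be a vector field with $\|X\|_{C^2}\le K$. For $\zeta=(z,e)$ take the pair of case (a) with $k=\ka X(\ka z)\cdot e$. We have $a_k(-\ell_k^-)=b_k(\ell_k^+)=0$, $L-L_k=O(\ka^2)$ and $\partial_kL_k=O(k)$. Hence
\[
|\phi^{k,o}(0)|\le C_K\ka^2,\qquad|\partial_k\phi^{k,o}(t)|\le Ct+C_K\ka,\qquad|\partial_k\psi^{k,o}(L-t)|\le Ct,
\]
where $o=L-\ell_k^+$ varies with $k$. So Proposition \ref{prop:dual} applies with $\tau=C_K\ka^2$ and $D=C|X^\top(\ka z)|+C_K\ka$, where $X^\top$ is the component orthogonal to $e$. Note that $\Hn(G)\le2P(E)\le C\ka^{-n}$. By \eqref{upper}, Lemma \ref{lem:taylor} and \eqref{em},
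\begin{multline}\label{test}
\tfrac4n\gamma|\Sn|+o(1)+C_K\ka^n|\{u=0\}|\ge c\ka^{n-2}\Big(\PB+\int_G\sd^2\Big)\\
+\gamma\int_{\ka G}\Big(\tfrac2nHX\cdot\nu-(X\cdot\nu)^2-\tfrac{n-2}n\Big)-C\int_{\ka G}|X^\top|^2 .
\end{multline}
In integrals over $\ka G$, curvatures are those of the rescaled surface. The choice $X=0$ gives \eqref{apriori}. With \eqref{constr} and $|E|=(1+O(\ka^2))P(E)$, this shows that both $\Hn(G)$ and $|E\cap\cG|$ equal $|E|+O(\ka^{1-n})$. In particular $\ka^n|\{u=0\}|\to0$. Using \eqref{badsurf} as well,
\[
\Hn(\ka\Sigma)\to2|\Sn|,\quad|\ka U|\to0,\quad\int_{\ka G}|A|^2\le C,\quad\int_{\ka(\Sigma\setminus G)}(1+|A|)\to0 .
\]

We now follow \cite[Proposition 3.1]{CG}. Let $m_1\ge m_2\ge\dots$ be the nonzero areas of $\ka\Sigma$ in the cubes of a unit grid. By \eqref{MS} applied to cut-offs, $\sum m_i^{(n-1)/n}\le C$, so that $\sum_{i\ge I}m_i\le CI^{-1/n}$. Along a subsequence there are thus mutually diverging points $z_i$ such that $\ka\Sigma-z_i$ converges to a varifold $V_i$, and the weights $\mu_i$ have total mass $2|\Sn|$.

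The first variations are bounded, so each $V_i$ is integral by Allard's theorem \cite{All}. By White's theorem \cite{Whi}, under such convergence the flat chains mod $2$ associated with cycles converge to the chain associated with the limit varifold. Since $|\ka U|\to0$, this chain is zero; that is, $V_i$ has even multiplicity. The bounds above also show that $V_i$ has mean curvature $\mathbf H_i\in L^2(\mu_i)$.

In \eqref{test} take $X=\sum_{i\le I}X_i(\cdot-z_i)$ with $X_i\in C_c^\infty$. As $\int_{\ka G}HX\cdot\nu=\int_{\ka\Sigma}\dv_\Sigma X+o(1)$, we obtain
\[
\sum_{i\le I}\int\Big(\tfrac2n\mathbf H_i\cdot X_i-|X_i|^2-C|X_i^\top|^2\Big)d\mu_i\le2|\Sn| .
\]
Let $X_i\to\mathbf H_i/n$ in $L^2(\mu_i)$. Since $\mathbf H_i$ is normal, this gives $\sum_i\int|\mathbf H_i|^2d\mu_i\le n^2\sum_i\mu_i(\R^d)$. So Proposition \ref{prop:will} applies to some nonzero $\frac12V_i$. Its mass is at most $|\Sn|$, hence it is a unit sphere and $V_i$ carries all the mass.
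\end{proof}

\section{Minimality of the shell for large $\lambda$}\label{sec4}
The last ingredient is a stability estimate. It concerns a sequence of surfaces and a bounded sequence of numbers $Q\ge0$. We write $o(Q)$ for a quantity bounded by $o(1)Q$, and $\sigma$ for a sign $\pm$.

\begin{proposition}\label{prop:stab}
Let $\Sigma$ be closed $C^{1,1}$ hypersurfaces bounding sets $U$ as in Section \ref{sec2}. Assume that $|U|\to0$, $\Hn(\Sigma)\to2|\Sn|$, and $\Sigma$ converges as a varifold to twice the unit sphere. Let $\rho_\pm\to1$ and $G\subset\Sigma$. Let $g:G\to[-2,2]$ equal $\sigma/\rho_\sigma$ where $|x-\sigma\nu|\le\frac12$, and assume that
\[
\int_G|A-gI|^2\le Q,\qquad\int_{\Sigma\setminus G}(1+|A|)=o(Q).
\]
Then there are points $c_\sigma\to0$ and disjoint sets $G_\sigma\subset G$ with the following properties, where $r=|x-c_\sigma|$ and $\xi_\sigma=\Hn(G_\sigma)-|\Sn|\rho_\sigma^n$.
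\begin{itemize}
\item[(i)] The function $v_\sigma=|x-c_\sigma-\sigma\rho_\sigma\nu|$ tends to $0$ uniformly on $G_\sigma$, and $\int_{G_\sigma}v_\sigma^2\le CQ$. Moreover
\[
\int_{\Sigma\setminus(G_+\cup G_-)}(1+|A|)+\big|U\setminus\{\tfrac34<|x|<\tfrac54\}\big|=o(Q).
\]
\item[(ii)] The radial projection of $G_\sigma$ from $c_\sigma$ covers $\Sn$ up to measure $o(Q)$, and
\[
\int_{G_\sigma}r^{-n}=|\Sn|+O(Q),\qquad\int_{G_\sigma}\Big(\sigma H-\frac nr\Big)=O(Q).
\]
\item[(iii)] We have $\xi_\sigma\to0$, $|U|=\sum_\sigma\sigma(\omega_d\rho_\sigma^d+\rho_\sigma\xi_\sigma/n)+O(Q)$, and
\[
\int_{G_\sigma}\Big(\sigma H-\frac n{\rho_\sigma}\Big)\ge-\frac{\xi_\sigma}{\rho_\sigma}-C\xi_\sigma^2-o(Q).
\]
\end{itemize}
\end{proposition}

We first derive the main results from it.

\begin{proof}[Proof of Proposition \ref{prop:main} and Theorem \ref{thm2}]
We translate $E$ as in Proposition \ref{prop:conv}. An index $\sigma$ refers to case (b) with $k=k_\sigma$. Then $\hat k_\sigma=\sigma\ka/\rho_\sigma$ with $\rho_\sigma=1+\sigma\ka t_*$.

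\emph{Step 1: choice of the potentials.} Let $\chi_+(z,e)=\chi(|\ka z-e|)$ and $\chi_-=1-\chi_+$. Here $0\le\chi\le1$ is smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Take $(\phi_\zeta,\psi_\zeta)=\sum_\sigma\chi_\sigma(\zeta)(\phi_\sigma,\psi_\sigma)$. Since $\phi_\sigma(0)=0$, $L_{k_+}-L_{k_-}=O(\ka^3)$ and $L-L_{k_\sigma}\ge\ka^{5/2}$,
\[
|\phi_+-\phi_-|(t)+|\psi_+-\psi_-|(L-t)\le C\ka t+C\ka^3\one_{t\ge\ka^{5/2}}\le C\varrho(t).
\]
So Proposition \ref{prop:dual} applies with $\tau=0$ and $D=C\one_{\{1/4\le|\ka z-e|\le5/4\}}$. Put
\[
Q=\ka^{n-2}\Big(\PB+\int_G\sum_\sigma\chi_\sigma\sd_\sigma^2\Big).
\]
This is bounded by \eqref{apriori}. By \eqref{badsurf}, Proposition \ref{prop:stab} applies to $\ka\Sigma$ with $g=\sum\chi_\sigma\hat k_\sigma/\ka$. We scale $G_\sigma$, $c_\sigma$ and $r$ back to $\Sigma$, and keep $\xi_\sigma$ and $v_\sigma$ unchanged. On $G_\sigma$ we have $\chi_\sigma=1$ and $D=0$. On the rest of $G$, the term $\ka^2D^2$ and all terms of Lemma \ref{lem:taylor} other than $c\,\sd^2$ are $O(\ka^2+\ka|A|)$. As $\mathsf f$ is affine in $(\phi,\psi)$, property (i) gives
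\begin{equation}\label{low}
\F(E)\ge\sum_\sigma\int_{G_\sigma}\Big(\se_\sigma+\sm_\sigma(H-n\hat k_\sigma)-C\ka^{5/2}\eps_+\Big)+\Pi|U|+c\ka^{2-n}Q .
\end{equation}

\emph{Step 2: $\ka^n\int_{G_\sigma}\eps_+\le CQ$.} In polar coordinates around $c_\sigma$, consider
\[
Y=\int_{\{t_*<u<L,\ \ka r>1/2\}}(\sigma\partial_ru)_+\,r^{-n}\,dx .
\]
Start from a point of $G_\sigma$ and move radially, outwards if $\sigma=+$ and inwards if $\sigma=-$. If $\sigma=+$, then $u$ reaches $L$. If $\sigma=-$, it does so before $\ka r=\frac12$, except for a set of directions of measure $o(Q)$. Indeed $\{u<L,\ \frac12<\ka r<\frac23\}$ is covered by $U$, $\cB$ and the rays through $G\setminus(G_+\cup G_-)$, so by (i) it has volume $o(Q)\ka^{-d}$. By (ii),
\[
Y\ge(L-t_*)(|\Sn|-o(Q)).
\]
We now bound $Y$ from above, ray by ray. On the rays through $G_{-\sigma}$ we have $\sigma\partial_ru<0$. The set $\cB$ and the rays through $G\setminus(G_+\cup G_-)$ contribute $o(Q)$. For $z\in G_\sigma$ and $r=|z-c_\sigma|$ we have $|z+t\nu-c_\sigma|=r+\sigma t+O(v_\sigma^2)$, and so
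\[
\frac{\det(I+tA)}{|z+t\nu-c_\sigma|^n}=r^{-n}\Big(1+\frac t{1+\sigma t/r}\Big(H-\frac{\sigma n}r\Big)+O(\sd_\sigma^2+\ka v_\sigma^2)\Big).
\]
This is at least $c\ka^n$, and we have to integrate it over $0<t<L-t_*-\eps_+$. In the coefficient of $H-\sigma n/r$ we may replace $r$ by $\rho_\sigma/\ka$, at the cost of an error of the same type. By (i) and (ii),
\[
Y\le(L-t_*)(|\Sn|+CQ)-c\ka^n\int_{G_\sigma}\eps_+ ,
\]
and the claim follows.

\emph{Step 3: conclusion.} By the definition of $\se_\sigma$,
\[
\F_\ka=\sum_\sigma\Big(|\Sn|(\rho_\sigma/\ka)^n\se_\sigma+\sigma\Pi\omega_d(\rho_\sigma/\ka)^d\Big).
\]
By \eqref{em} we have $0<\sigma\sm_\sigma\le C\ka$. Insert (iii) and Step 2 in \eqref{low}, and recall that $\Pi=O(\ka^4)$. We find
\[
\F(E)-\F_\ka\ge\ka^{-n}\sum_\sigma\xi_\sigma\Big(\se_\sigma-\hat k_\sigma\sm_\sigma+\frac\Pi{n\hat k_\sigma}\Big)+\ka^{2-n}(cQ-C|\xi|^2).
\]
The sum vanishes by \eqref{crit}. So \eqref{upper} gives $Q\le C|\xi|^2$.

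Next we use $P(E)=P(S_\ka)$ and $|E|=|S_\ka|$. By \eqref{constr}, (i) and (iii), these give respectively
\[
|\xi_++\xi_-|\le C(Q+\ka\sqrt Q+\ka|\xi|),\qquad|\xi_+-\xi_-|\le C(Q+\ka\sqrt Q+\ka|\xi|).
\]
Hence $|\xi|\le C(|\xi|+\ka)|\xi|$. As $\xi\to0$, eventually $\xi=0$ and $Q=0$. In particular $\F(E)\ge\F_\ka$, so that $\cWp^p(E)=\mathcal T_\ka$.

By (i) and (ii), $G_\sigma$ is now almost all of the sphere of radius $\rho_\sigma/\ka$ around $c_\sigma$. Its rays are radial, with $\eps_\pm=0$ and $t_0=o_\sigma$. They fill the annuli
\[
\{1/\ka<|x-c_+|<1/\ka+L\}\quad\text{and}\quad\{1/\ka-L<|x-c_-|<1/\ka\}.
\]
These must be essentially disjoint, and $\ka|c_+-c_-|\to0$, so $c_+=c_-$. Thus $E\supset c_++S_\ka$, and the two sets have the same volume.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By \cite[Theorem 1.1 and Proposition 3.2]{CG}, minimizers exist and are bounded, and their perimeter tends to infinity with $\lambda$. By Theorem \ref{thm2} they are shells for large $\lambda$. By Proposition \ref{prop:main} we have $\cWp^p(S_\ka)=\mathcal T_\ka$. With \eqref{expN} and $m(k)=1+O(k^2)$, it follows that
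\begin{equation}\label{Theta}
\Theta(\ka):=\frac{\cWp^p(S_\ka)P(S_\ka)^p}{|S_\ka|^{p+1}}=1+\gamma\ka^2+O(\ka^3),
\end{equation}
and $\Theta$ is smooth up to $\ka=0$. For the shell of volume $\omega_d$ homothetic to $S_\ka$, put $h=\omega_d/P$. Then $h$ is $\ka^{n/d}$ times a positive smooth function of $\ka$. The thickness is $(2+o(1))h$, the radii are $(1+o(1))(2dh)^{-1/n}$ and also $(1+o(1))h/\ka$, and the energy is
\[
\omega_d/h+\lambda(\omega_dh^p\Theta)^\alpha .
\]
The first two derivatives of $\log\Theta$ with respect to $\log h$ tend to $0$ with $h$. So the energy is strictly convex in $\log h$ for $h$ below a threshold independent of $\lambda$, which gives uniqueness. For $\Theta=1$ the minimum is at $h_\lambda$. Hence the true minimum is at $h_\lambda(1+O(\ka^2))$, and the expansion follows from \eqref{Theta}. For $\lambda\le\lambda_1$, the last assertion is contained in \cite[Theorem 1.1]{CG}.
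\end{proof}

\subsection{Proof of Proposition \ref{prop:stab}}
\emph{Step 1: extraction of two sheets.} Let $v=\min(v_+,v_-,\frac18)$. Choose $c_\pm$ in $\bar B_{1/8}$ so as to minimize $\sT=\int_\Sigma v^2$, and put $Z=\sT+Q$. Comparison with $c_\pm=0$ shows that $\sT\to0$. Since $|U|\to0$, we have $\nu\,\Hn|_\Sigma\rightharpoonup0$, so in the limit each of the orientations $\nu=\pm x$ covers the sphere once. Hence $c_\pm\to0$. The sets $\{v_\sigma<\frac18\}$ are disjoint, and minimality gives
\begin{equation}\label{center}
\int_{\{v_\sigma<1/8\}}(x-c_\sigma-\sigma\rho_\sigma\nu)=0 .
\end{equation}
For fixed $\delta\in(0,\frac18)$,
\[
\int_{\{v>\delta/2\}}(1+|A|)\le C_\delta(\sT+\sqrt{\sT Q})+o(Q),
\]
which is both $o(1)$ and $O(Z)$. Apply \eqref{MS} to $\min(1,(2v/\delta-1)_+)$, noting that $|\nabla v|\le C(1+|A|)$. Since $n/(n-1)>1$, we get $\Hn(\{v\ge\delta\})=o(Z)$; for $n=1$ this set is eventually empty. By Cauchy--Schwarz,
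\begin{equation}\label{tail}
\int_{\{v\ge\delta\}}(1+|A|)=o(Z).
\end{equation}
By a diagonal argument and the coarea formula, we can let $\delta\to0$ so slowly that \eqref{tail} still holds and the sets $\Sigma_\sigma=\{v_\sigma<\delta\}$ have boundary measure $o(Z)$. Put $G_\sigma=G\cap\Sigma_\sigma$. The relative isoperimetric inequality in $B_{3/4}$ and outside $B_{5/4}$ gives $|U\setminus\{\frac34<|x|<\frac54\}|=o(Z)$.

\emph{Step 2: a spectral gap.} Fix $\sigma$. Translate, rescale and replace $\nu$ by $\sigma\nu$, so that $c_\sigma=0$, $\rho_\sigma=1$ and $\nu$ points outwards. On $\Sigma_\sigma$ write $x=r\omega$ with $|\omega|=1$, $r=1+f$ and $\nu\cdot\omega=\cos\theta$. Then $f^2+\theta^2$ is comparable to $v_\sigma^2$ and is uniformly $o(1)$. Integrals without a domain are over $\Sigma_\sigma$.

Let $M(\omega)$ be the number of points of $\Sigma_\sigma$ above $\omega$. The radial projection preserves orientation, so $M$ is an integer-valued function of total variation $o(Z)$. Its mean tends to $1$. The Poincar\'e inequality, centered at a median, gives $\int_{\Sn}|M-1|=o(Z)$. In particular
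\begin{equation}\label{solid}
\int r^{-n}\cos\theta=|\Sn|+o(Z).
\end{equation}
On $\{M=1\}$ let $F$ be $f$ seen as a function of $\omega$, and let $W$ be its gradient along the sheet, so that $|W|=r\tan\theta$. Set $F=0$ and $W=0$ elsewhere. Stokes' theorem on $\Sigma_\sigma$ gives, for every tangent field $X$ on $\Sn$,
\begin{equation}\label{stokes}
\int_{\Sn}(F\dv X+W\cdot X)=o(Z)\big(\|X\|_\infty+\|\dv X\|_\infty\big).
\end{equation}
Write $F=F_0+F_1+F_2$, where $F_0$ is constant, $F_1$ is a spherical harmonic of degree one, and $F_2$ contains the higher degrees. Stokes' theorem also gives $\int\nu=o(Z)$. So by \eqref{center} and \eqref{tail},
\[
o(Z)=\int x=d\int_{\Sn}F\omega+O(\sT)+o(Z),
\]
and therefore $\|F_1\|_2^2=o(Z)$. Let $-\Delta\varphi=F_2$. As $F_2$ is bounded, so is $\nabla\varphi$, and $\|\nabla\varphi\|_2^2\le\|F_2\|_2^2/(2d)$. Taking $X=\nabla\varphi$ in \eqref{stokes} yields $2d\|F_2\|_2^2\le\|W\|_2^2+o(Z)$. Since $2d>n$,
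\begin{equation}\label{gap}
\int(\theta^2-nf^2)\ge c\int(\theta^2+f^2)-C\Big(\int f\Big)^2-o(Z).
\end{equation}

\emph{Step 3: first variations.} Apply the divergence theorem on $\Sigma_\sigma$ to the fields $\omega$ and $f\omega$. Their tangential divergences are $(n-\sin^2\theta)/r$ and $\sin^2\theta+f(n-\sin^2\theta)/r$. The boundary terms and all cubic terms are $o(Z)$. We obtain
\begin{gather}
\int\Big(H-\frac nr\Big)=\Big(\frac n2-1\Big)\int\theta^2+o(Z),\label{var1}\\
\int(\theta^2-nf^2)=\int(H-n)f+o(Z)\le C\sqrt{Q\sT}+o(Z).\label{var2}
\end{gather}
Since $\int(H-n)=O(\sqrt Q)$ and $\sT^2=o(Z)$, \eqref{var1} gives $(\int f)^2\le CQ+o(Z)$. Combine this with \eqref{gap} and \eqref{var2}, sum over $\sigma$, and use \eqref{tail}. The result is $\sT\le C(Q+\sqrt{Q\sT})+o(Z)$, whence $Z\le CQ$. Properties (i) and (ii) now follow from Step 1, the bound on $M-1$, \eqref{solid} and \eqref{var1}.

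For (iii), \eqref{solid} gives
\[
\xi_\sigma=\int\Big(nf-\frac{n(n+1)}2f^2+\frac12\theta^2\Big)+o(Q).
\]
In particular $\xi_\sigma\to0$ and $(\int f)^2\le C\xi_\sigma^2+o(Q)$. Adding \eqref{var1} and using \eqref{gap},
\[
\int(H-n)+\xi_\sigma=\frac{n-1}2\int(\theta^2-nf^2)+o(Q)\ge-C\xi_\sigma^2-o(Q).
\]
This is the inequality in (iii). Similarly,
\[
\frac1d\int x\cdot\nu=\frac1d\Big(|\Sn|+\xi_\sigma+\int f\Big)+O(Q)=\omega_d+\frac{\xi_\sigma}n+O(Q).
\]
Finally, return to the original coordinates and apply the divergence theorem in $U$ to a compactly supported field equal to $x$ on $B_2$. By Step 1 and $\int_{\Sigma_\sigma}\nu=o(Q)$,
\[
d|U|=\sum_\sigma\int_{\Sigma_\sigma}(x-c_\sigma)\cdot\nu+o(Q),
\]
which gives the formula for $|U|$.\qed

\end{document}
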